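# Stochastic Viscosity Solutions without Stochastic Characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove comparison, existence and stability for stochastic viscosity solutions, defined by pathwise Taylor expansions, when the noise is too irregular in space for the method of characteristics. For uniformly elliptic, possibly nonconvex, second order equations, the noise coefficient $g(x,Du)$ may be nonlinear in the gradient and need only be $C^{1+\varepsilon}$ in $x$. For superlinear Hamilton–Jacobi equations with transport noise, $C^{1/2+\varepsilon}$ suffices, although the underlying stochastic differential equation may then be ill posed. Neither exponent can be lowered. The dimension and the number of Brownian motions are arbitrary. The proofs replace the characteristics by solutions of an auxiliary stochastic heat equation of fractional order.

*AMS subject classification:* 60H15, 35R60, 35D40, 49L25.

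## 1. Introduction

Buckdahn, Bulla and Ma [4] approached the fully nonlinear stochastic PDE
$$du=f(x,u,Du,D^2u)\,dt+g^k(x,Du)\circ dB^k_t \tag{1.1}$$
through *pathwise Taylor expansions*. Outside a single null set, a smooth random field with diffusion part $g(x,Du)$ can be expanded around every point $(\tau,\xi)$ as
$$u(t,x)=u(\tau,\xi)+P[a,p,X](t,x)+o(|t-\tau|+|x-\xi|^2).$$
Here $P$ is a polynomial in the increments of time, space and the noise, determined by $g$ and three coefficients $(a,p,X)$. Equation (1.1) becomes $a=f(\xi,u,p,X)$, and one-sided expansions give a notion of viscosity solution. Uniqueness was left to later work. Buckdahn, Keller, Ma and Zhang [5] completed the theory for $g$ linear in $Du$, and stated the general comparison principle as an open problem.

Since the founding papers of Lions and Souganidis [19], the main tool for space-dependent gradient noise has been the system of stochastic characteristics. This system involves $D_xg$, and the method needs it to generate a differentiable flow. In this paper we dispense with it. We find that the noise needs just over *half as many derivatives as the order of the equation*.

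* If $f$ is uniformly elliptic, then (1.1) is well posed for $g$ of class $C^\alpha$ in $x$, for any $\alpha>1$. No convexity of $f$ or $g$, and no commutation of the $g^k$, is assumed.
* The stochastic HJB equation of pathwise control,
$$-du=\Big\{\tfrac12\operatorname{tr}(\sigma\sigma^*D^2u)-H(x,Du)\Big\}dt+\sigma_k(x)\cdot Du\,\overleftarrow{dB}{}^k_t,\qquad u(T,\cdot)=u_T, \tag{1.2}$$
is well posed for superlinear $H$ and $\sigma\in C^\alpha$, for any $\alpha>\frac12$. The arrow denotes a backward Itô integral. The equation is of first order, because the trace term is only an Itô correction.
* The first statement fails for every $\alpha<1$, and the second fails at $\alpha=\frac12$.

The main difficulty is to find test functions. Our starting point is that only the diffusion part of a test function is prescribed, while its drift may be any continuous field. We therefore solve equations of the form
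$$dV=-\Lambda(1-\Delta)^{\theta/2}V\,dt+\mathcal G^k(V)\,dB^k_t. \tag{1.3}$$
If the noise coefficient is $C^\alpha$, then $V$ has almost $\alpha+\theta/2$ derivatives. The artificial drift is thus a continuous function when $\alpha>\theta/2$. We take $\theta$ slightly larger than $2$ for (1.1), and $\theta=1$ for (1.2). In the second case we obtain a Doss–Sussmann transformation for an SDE that need not have a flow.

Let us describe the closest earlier work. Flow transformations were used in [6, 7] and by Caruana, Friz and Oberhauser [8], whose transport noise must generate $C^3$-diffeomorphisms. Quadratic space-dependent Hamiltonians are treated in [12]. Section 9 of [22] describes work of Lions and Souganidis on convex Hamiltonians and on several Brownian paths, based on smooth solutions of a doubled equation. We take the doubled Hamiltonian from that theory. Low regularity of space-independent Hamiltonians is studied in [18].

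The gradient bound in our comparison proof adapts the Ishii–Lions method [14], in the form of a reflection coupling (see [20]). Perron's method was brought to pathwise equations by Seeger [21]. The use of (1.3) is related in spirit to the damped conjugacies of [13] and to Zvonkin's transformation [24], which was recently applied to viscosity solutions with distributional drift in [3].

Section 2 contains the definitions and main results. Sections 3 and 4 construct the test functions and their Taylor expansions. Equations (1.1) and (1.2) are treated in Sections 5 and 6, and Section 7 gives the counterexamples.

## 2. Preliminaries and Statement of the Main Theorems

Let $B$ be an $\ell$-dimensional Brownian motion with its augmented filtration, and fix $T>0$. Repeated indices $j,k$ are summed from $1$ to $\ell$. For $s,t\in[0,T]$, in either order, put
$$B_{st}=B_t-B_s,\qquad \mathbb B^{jk}_{st}=\int_s^tB^j_r\circ dB^k_r-B^j_sB^k_{st}.$$
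Almost surely, for every $\kappa<\frac12$,
$$|B_{st}|+|\mathbb B_{st}|^{1/2}\le C_\kappa|t-s|^\kappa,\qquad \mathbb B^{jk}_{st}+\mathbb B^{kj}_{st}=\mathbb B^{jk}_{st}+\mathbb B^{jk}_{ts}=B^j_{st}B^k_{st}. \tag{2.1}$$

Functions on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ are identified with periodic functions. For non-integer $\beta>0$, $\|\cdot\|_\beta$ is the norm of $C^\beta$, chosen to dominate the sup norms of the derivatives of order less than $\beta$. Matrices carry the operator norm. We write $g_n,\sigma_n$ for standard mollifications of $g,\sigma$ in $x$. Constants may change from line to line.

### 2.1 The second order equation

We assume the following.

**(G)** The map $g:\mathbb T^d\times\mathbb R^d\to\mathbb R^\ell$ is smooth in $p$, and for some $\alpha\in(1,2)$,
$$\|D_p^ig(\cdot,p)\|_\alpha\le C_i(1+|p|)^{1-i},\qquad i\ge0.$$

**(F)** The function $f$ is periodic in $x$ and has the Isaacs form
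$$f(x,u,p,X)=\inf_\iota\sup_{\iota'}\big\{\operatorname{tr}(\Sigma_{\iota\iota'}(x)^2X)+F_{\iota\iota'}(x,u,p)\big\}.$$
Uniformly in the indices, $\Sigma$ is symmetric, bounded and Lipschitz, with $\Sigma\ge\lambda I$ for some $\lambda>0$. Also $F$ is nonincreasing in $u$, $|F(x,0,0)|\le C$, and
$$|F(x,u,p)-F(y,v,q)|\le C\big\{|u-v|+(1+|p|+|q|)|p-q|+(1+|u|+|p|^2)|x-y|\big\}.$$

Fix a base point $(\tau,\xi)$ and a triple $(a,p,X)$ with $X$ symmetric. Evaluating $g,g_x,g_p$ at $(\xi,p)$, define
$$\tilde x=x-\xi+g^k_pB^k_{\tau t},\qquad \varrho=|t-\tau|^{1/2}+|x-\xi|,$$
$$\Pi[p](t,x)=p\cdot(x-\xi)+g^kB^k_{\tau t}+g^k_x\cdot(x-\xi)B^k_{\tau t}+g^j_x\cdot g^k_p\,\mathbb B^{jk}_{\tau t},$$
$$P[a,p,X](t,x)=\Pi[p](t,x)+a(t-\tau)+\tfrac12\langle X\tilde x,\tilde x\rangle. \tag{2.2}$$
For $\ell=1$ this is the Taylor polynomial of [4, Section 6]. It contains only first derivatives of $g$.

**Definition 2.1.** Fix a sample path. For $0<\tau<T$, write $(a,p,X)\in J^+u(\tau,\xi)$ if, for some $C,\delta>0$,
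$$u(t,x)\le u(\tau,\xi)+P[a,p,X](t,x)+C\varrho^{2+\delta}\quad\text{near }(\tau,\xi).$$
A bounded upper semicontinuous function $u$ on $[0,T)\times\mathbb T^d$ is a *subsolution* of (1.1) if $a\le f(\xi,u(\tau,\xi),p,X)$ for all such triples. The set $J^-$ and lower semicontinuous *supersolutions* are defined symmetrically. A *solution* is both a subsolution and a supersolution.

Apart from the choice of neighborhoods and remainders, this is the jet definition of [4, 5].

**Theorem 2.2.** *Assume (G). There is an event of probability one, depending only on $g$, on which (i) and (ii) hold for every $f$ satisfying (F).*

*(i) If $u$ is a subsolution, $v$ is a supersolution and $u(0,\cdot)\le v(0,\cdot)$, then $u\le v$.*

*(ii) For each $u_0\in C(\mathbb T^d)$ there is a unique solution with $u(0,\cdot)=u_0$.*

*Moreover, for fixed $f$ and $u_0$:*

*(iii) The solution is adapted. It coincides with any adapted Itô solution whose paths are continuous in $C^{2+\varepsilon}$.*

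*(iv) The solutions $u_n$ associated with $g_n$ converge to $u$ locally uniformly, in probability.*

### 2.2 The first order equation

Now let $\sigma\in C^\alpha(\mathbb T^d;\mathbb R^{d\times\ell})$ with $\frac12<\alpha<1$, and assume:

**(H)** $H$ is continuous on $\mathbb T^d\times\mathbb R^d$ and $C^1$ in $p$. For some $\nu>1$, $c>0$ and a modulus $\varpi$,
$$p\cdot H_p-H\ge c|p|^\nu-C,\qquad |H_p|\le C(1+|p|^{\nu-1}),$$
$$|H(x,p)-H(y,p)|\le\varpi(|x-y|)(1+|p|^\nu).$$

A Picard iterate takes the place of the Taylor polynomial. Set
$$\Gamma^0_{st}(x)=x,\qquad \Gamma^{i+1}_{st}(x)=x+\int_s^t\sigma(\Gamma^i_{sr}(x))\,dB_r,\qquad s\le t.$$
These fields have continuous versions (see Section 6). The sequence
$$\mu_0=\tfrac12,\qquad \mu_{i+1}=\tfrac12+\alpha\min(\mu_i,1)$$
reaches $\frac12+\alpha$ in finitely many steps, because the fixed point of $\mu\mapsto\frac12+\alpha\mu$ exceeds $1$. Fix $m$ with $\mu_m=\frac12+\alpha$, and put $\Gamma=\Gamma^m$.

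**Definition 2.3.** A continuous function $u$ on $[0,T]\times\mathbb T^d$ is a *subsolution* of (1.2) if $-a+H(\xi,p)\le0$ whenever $\tau<T$ and
$$u(t,x)\le u(\tau,\xi)+a(t-\tau)+p\cdot(x-\Gamma_{\tau t}(\xi))+o\big(t-\tau+|x-\Gamma_{\tau t}(\xi)|\big)$$
as $(t,x)\to(\tau,\xi)$ with $t\ge\tau$. Supersolutions and solutions are defined accordingly.

We call $(\Phi,b)$ an *approximate flow* for $\sigma$ if each $\Phi_t$ is a $C^1$-diffeomorphism of $\mathbb R^d$, the maps $\Phi_t-\mathrm{id}$ and $b_t$ are periodic, $\Phi,D\Phi,b$ are jointly continuous, and for some $C,\delta>0$,
$$\Big|\Phi_t(y)-\Gamma_{st}(\Phi_s(y))-\int_s^tb_r(y)\,dr\Big|\le C(t-s)^{1+\delta}\quad\text{for all }s\le t\text{ and all }y. \tag{2.3}$$

**Theorem 2.4.** *Let $\sigma\in C^\alpha$ with $\frac12<\alpha<1$.*

*(i) Almost surely, an approximate flow exists.*

*(ii) On this event, for every $H$ satisfying (H), a subsolution and a supersolution of (1.2) that are ordered at time $T$ are ordered everywhere. For each $u_T\in C(\mathbb T^d)$ there is a unique solution $u$.*

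*(iii) The Doss–Sussmann solutions $u_n$ associated with $\sigma_n$ converge to $u$ uniformly, in probability. In particular, $u(t,\cdot)$ is measurable with respect to the increments of $B$ on $[t,T]$.*

The next result shows that the exponents are optimal.

**Theorem 2.5.** *(i) Let $d=\ell=1$, $f=\max(X,3X)$ and $u_0=0$. There is $g=g(x)\in\bigcap_{\alpha<1}C^\alpha$ such that, for each $t\in(0,T)$, $\int u_n(t,x)\,dx\to+\infty$ almost surely.*

*(ii) Let $d=2$, $H=\frac12|p|^2$ and $u_T=\cos2\pi x_2$. There are $\ell$ and $\sigma\in C^{1/2}$ such that $u_n(t,x)\to-1$ in probability for all $t<T$ and all $x$.*

**Remark 2.6.** The proof of Theorem 2.4 also works for $\ell=\infty$, with Hilbert–Schmidt norms. It therefore covers periodic velocity fields of Kraichnan type (cf. [16]) with exponent above $\frac12$. For (1.1), we do not treat the endpoint $\alpha=1$ or a dependence of $g$ on $u$.

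**Example 2.7.** Assumption (G) holds for
$$g^k=a_k(x)\sqrt{1+|p|^2}+\sigma_k(x)\cdot p+c_k(x)$$
with arbitrary $C^{1+\varepsilon}$ coefficients. Theorem 2.4 allows $\sigma(x)=|x|^\alpha I$ near the origin. For $d\ge2$, the equation $dX=\sigma(X)dB$ then has more than one solution starting at $0$ (cf. [23]).

## 3. Some basic estimates

In this section functions are $L$-periodic on $\mathbb R^n$, with $L\ge1$, and $A=(1-\Delta)^{\theta/2}$. The first lemma is a standard smoothing estimate, in which we need to track $L$ and $\Lambda$.

**Lemma 3.1.** *Let $\alpha,\beta>0$ be non-integers with $\beta<\alpha+\theta/2$. For a progressively measurable field $h$ and $\Lambda\ge1$, put $Z_t=\int_0^te^{-\Lambda(t-s)A}h_s\,dB_s$. For all large $q$,*
$$\mathbb E\sup_{t\le T}\|Z_t\|_\beta^q\le C_qL^n\Lambda^{1-q/2}\int_0^T\mathbb E\|h_t\|_\alpha^q\,dt,$$
*with $C_q$ independent of $L,\Lambda,T$. If the right side is finite, $Z$ is continuous in $C^\beta$.*

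*Proof.* Brownian scaling reduces the claim to $\Lambda=1$. Choose $\kappa\in(0,\frac12)$ and $q>1/\kappa$ with $\beta+n/q<\alpha+\theta(\frac12-\kappa)$. The factorization formula of [11] reads
$$Z_t=c_\kappa\int_0^t(t-s)^{\kappa-1}e^{-(t-s)A}Y_s\,ds,\qquad Y_t=\int_0^t(t-s)^{-\kappa}e^{-(t-s)A}h_s\,dB_s.$$
The Littlewood–Paley blocks $\Delta_i$, $i\ge0$, satisfy (see [2, Chapter 2])
$$\|\Delta_ie^{-tA}h\|_\infty\le Ce^{-ct2^{i\theta}}2^{-i\alpha}\|h\|_\alpha,\qquad \|\Delta_iY\|_\infty\le C2^{in/q}\|\Delta_iY\|_{L^q([0,L]^n)}.$$
The Burkholder–Davis–Gundy (BDG) inequality and Young's convolution inequality give, for each $x$,
$$\int_0^T\mathbb E|\Delta_iY_t(x)|^qdt\le C2^{-iq(\alpha+\theta(1/2-\kappa))}\int_0^T\mathbb E\|h_t\|_\alpha^qdt.$$
Integrating in $x$ and summing in $i$, we get $\int_0^T\mathbb E\|Y_t\|_\beta^qdt\le CL^n\int_0^T\mathbb E\|h_t\|_\alpha^qdt$.

Since $s^{\kappa-1}e^{-cs}\in L^{q/(q-1)}(0,\infty)$, Hölder's inequality proves the estimate. The bound on $Y$ also holds with a slightly larger $\beta$, so the factorization formula gives continuity. ∎

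**Proposition 3.2.** *Let $\theta<\beta<\alpha+\theta/2$, with $\beta-\theta<1$. Let $\mathcal G$ be a Lipschitz map from the closed unit ball of $C^\beta$ to $C^\alpha$, bounded by $K$. For each $\Lambda\ge1$ there is an adapted continuous $C^\beta$-valued process $V$, with $V_0=0$, that solves (1.3) pointwise until its norm reaches $1$. The event $E=\{\sup_{t\le T}\|V_t\|_\beta<1\}$ satisfies*
$$\mathbb P(E^c)\le C_qL^nT\Lambda\,(K^2/\Lambda)^{q/2}\quad\text{for all large }q. \tag{3.1}$$
*The fields $1_EV$ and $1_EAV$ are Hölder continuous in $(t,x)$, and the moments of their Hölder norms are bounded in terms of $K,\Lambda,L,T$. If such maps $\mathcal G_i$ converge uniformly to $\mathcal G$, then $V_i\to V$ in $L^q(\Omega;C([0,T];C^\beta))$.*

*Proof.* Extend $\mathcal G$ to $C^\beta$ by radial retraction onto the ball. By Lemma 3.1, Picard iteration solves
$$V_t=\int_0^te^{-\Lambda(t-s)A}\mathcal G(V_s)\,dB_s.$$
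The same lemma gives (3.1) and, with Gronwall's inequality, the last assertion. The equation holds pointwise because $A:C^\beta\to C^{\beta-\theta}$ is bounded.

The equation implies $\|1_E(V_t(x)-V_s(x))\|_{L^q}\le C|t-s|^{1/2}$. Kolmogorov's criterion gives the Hölder bound for $V$. Interpolation with $\|V_t\|_\beta\le1$ gives it for $AV$. ∎

We shall mostly use the following case. Let $1<\alpha<2$, $\beta=1+\alpha$ and $2<\theta<1+\alpha$. Suppose that
$$\|D_p^iG(\cdot,p)\|_\alpha\le K\qquad\text{for }i\le3,\ |p|\le1. \tag{3.2}$$
By the chain rule, $\mathcal G(V)=G(\cdot,DV)$ is Lipschitz and bounded by $CK$ on the unit ball. We call the resulting process $V$ a *corrector* of $G$.

The next lemma turns moment estimates into estimates with a universal null set.

**Lemma 3.3.** *Let $R(s,t,x)$ be a random field, where $0\le s\le t\le T$ and $x$ lies in a cube. Suppose that $\|R(s,t,x)\|_{L^q}\le C_q(t-s)^\mu$ for all $q$. For $0<\mu'<\mu$ and $0<\kappa<1$ there is a random variable $\Xi$, with $\mathbb E\Xi\le C$, such that for all $s<t$ and all $x$,*
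$$|R(s,t,x)|\le C\big(\Xi+[R]_\kappa\big)(t-s)^{\mu'}.$$
*Here $[R]_\kappa$ is the joint Hölder seminorm.*

*Proof.* Fix an integer $J\ge\max(1,\mu'/\kappa)$. Let $\Xi_i$ be the maximum of $|R|$ over those points of a grid of relative mesh $2^{-Ji}$ for which $t-s\le 2T2^{-i}$. Then $\mathbb E\Xi_i\le C_q2^{Ji(n+2)/q-i\mu}$. Taking $q$ large, we see that $\Xi=\sum_i2^{i\mu'}\Xi_i$ is integrable.

If $T2^{-i-1}<t-s\le T2^{-i}$, rounding to the grid gives $|R|\le\Xi_i+C[R]_\kappa2^{-Ji\kappa}$. This proves the claim. ∎

## 4. Taylor expansions and test functions

Assume (G). A continuous function $\phi$, given with a continuous function $\partial\phi$, is a *test function* if $D\phi$ and $D^2\phi$ are continuous and, on each compact subset of its domain,
$$\big|\phi(t,x)-\phi(\tau,\xi)-P[(\partial\phi,D\phi,D^2\phi)(\tau,\xi)](t,x)\big|\le C\varrho^{2+\delta} \tag{4.1}$$
for some $C,\delta>0$. We call $(\partial\phi,D\phi,D^2\phi)$ its *jet*. Adding a function $\vartheta(t)$ with Hölder continuous derivative adds $\vartheta'$ to $\partial\phi$.

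This definition and the next proposition are local. They apply to any Hamiltonian whose $p$-derivatives are locally bounded in $C^\alpha$.

**Proposition 4.1.** *Let $\varsigma\le T$ be a stopping time and $0<\varepsilon\le\alpha-1$. Let $\phi$ be an adapted field on an open set such that, for $t\le\varsigma$,*
$$d\phi=b\,dt+h^k\,dB^k,\qquad h^k=g^k(x,D\phi),\qquad \|\phi_t\|_{2+\varepsilon}+\|b_t\|_\varepsilon\le K,$$
*with $K$ deterministic. Suppose that $b$ is Hölder continuous in $(t,x)$ on $\{\varsigma=T\}$. Then, almost surely on this event, $\phi$ is a test function with*
$$\partial\phi=b-\tfrac12c^{kk},\qquad c^{jk}=g^k_p(x,D\phi)\cdot Dh^j. \tag{4.2}$$

*Proof.* Work on a compact cube. Let $s<t$, with $\eta=(t-s)^{1/2}$ small. Write $Y=\mathcal O(\eta^\mu)$ if $\|1_{\{t\le\varsigma\}}Y\|_{L^q}\le C_q\eta^\mu$ for all $q$.

Since $b$ need not be differentiable, we mollify the equation with an even kernel $K_\eta$ of width $\eta$. The field $h$ is bounded in $C^{1+\varepsilon}$, and so
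$$|K_\eta*D\phi-D\phi|\le C\eta^{1+\varepsilon},\qquad |K_\eta*D^2\phi-D^2\phi|+|K_\eta*Dh-Dh|\le C\eta^\varepsilon,$$
$$|DK_\eta*b|+|D^2K_\eta*h|+\eta|D^2K_\eta*b|\le C\eta^{\varepsilon-1}.$$
Differentiating the mollified equation and using BDG, we obtain
$$D\phi_t-D\phi_s=\int_s^tDh^j_r\,dB^j_r+\mathcal O(\eta^{1+\varepsilon}),\qquad D^2\phi_t-D^2\phi_s=\mathcal O(\eta^\varepsilon).$$
By Kolmogorov's criterion, $\phi,D\phi,D^2\phi$ are jointly Hölder continuous on $\{\varsigma=T\}$. So far the time regularity of $b$ has not been used.

The increments of $Dh^j=g^j_x+D^2\phi\,g^j_p$ are $\mathcal O(\eta^\varepsilon)$. Hence, successively,
$$D\phi_t-D\phi_s=Dh^j_sB^j_{st}+\mathcal O(\eta^{1+\varepsilon}),\qquad h^k_t-h^k_s=c^{jk}_sB^j_{st}+\mathcal O(\eta^{1+\varepsilon}),$$
$$\phi_t-\phi_s=\int_s^tb_r\,dr+h^k_sB^k_{st}+c^{jk}_s\mathbb B^{jk}_{st}-\tfrac12c^{kk}_s(t-s)+\mathcal O(\eta^{2+\varepsilon}).$$
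Apply Lemma 3.3 to the three remainders, multiplied by $1_{\{\varsigma=T\}}$. The expansions then hold pathwise and uniformly, with some $\delta>0$ in place of $\varepsilon$. After decreasing $\delta$, we may also replace $\int_s^tb_rdr$ by $b_s(t-s)$.

To expand backward in time, substitute $h^k_s=h^k_t-c^{jk}_tB^j_{st}+O(\eta^{1+\delta})$ in the last expansion. By (2.1) and the Hölder continuity of the coefficients, again with a smaller $\delta$,
$$\phi_s-\phi_t=\partial\phi_t\,(s-t)+h^k_tB^k_{ts}+c^{jk}_t\mathbb B^{jk}_{ts}+O(\eta^{2+\delta}).$$
The expansion of $D\phi$ is reversed in the same way.

Finally, expand $\phi_t(x)$ in space around $\xi$, and insert the temporal expansions of $\phi_t(\xi)$, $D\phi_t(\xi)$ and $D^2\phi_t(\xi)$. By (2.1), the terms containing $D^2\phi_\tau(\xi)$ add up to the quadratic form in (2.2). This gives (4.1). ∎

**Lemma 4.2.** *The following hold almost surely.*

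*(i) For every $\psi$ in a fixed countable set of smooth functions, dense in $C(\mathbb T^d)$, there is a periodic test function on $[0,T]\times\mathbb R^d$ with $\phi(0,\cdot)=\psi$.*

*(ii) For every $R\in\mathbb N$ there is a family of test functions on $[0,T]\times[-2,2]^d$ that realizes every jet with $|a|,|p|,|X|\le R$ at every point of $[0,T]\times[0,1]^d$. Within this family the constants in (4.1) are uniform and the jets are equicontinuous.*

*Proof.* (i) Let $V$ be a corrector of $G(x,p)=g(x,D\psi(x)+p)$. By (3.1), almost surely the event $E$ occurs for some $\Lambda\in\mathbb N$. Apply Proposition 4.1 to $\psi+V$.

(ii) Regard $\pi=(\bar\xi,\bar p,\bar X)$ as additional space variables, and put
$$\psi(x,\pi)=\bar p\cdot(x-\bar\xi)+\tfrac12\langle\bar X(x-\bar\xi),x-\bar\xi\rangle.$$
Multiply $g(x,D_x\psi+p)$ by a cutoff in $(x,\pi)$ equal to $1$ on a large ball, and periodize. As in (i), a corrector $V$ makes $\psi+V$ a test function of $(x,\pi)$ on this ball, for the Hamiltonian $g(x,p)$, where $p$ is the gradient in $x$ alone. Freezing $\pi$ gives a uniform family of test functions of $x$.

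Given $(\tau,\xi,p,X)$, take $\bar\xi=\xi$. Brouwer's theorem solves
$$(\bar p,\bar X)=(p,X)-(D_xV,D_x^2V)(\tau,\xi,\pi)$$
in the set $|\bar p|,|\bar X|\le R+1$. Adding a bounded multiple of $t$ adjusts $a$. ∎

**Lemma 4.3.** *(i) Let $(a,p,X)\in J^+u(\tau,\xi)$ and $\varepsilon>0$. There is a test function $\phi$, with jet $(a,p,X+2\varepsilon I)$ at $(\tau,\xi)$, such that $u-\phi$ has a strict local maximum there.*

*(ii) A test function with $\partial\phi\le f(x,\phi,D\phi,D^2\phi)$ is a subsolution.*

*The symmetric statements hold for supersolutions.*

*Proof.* By (2.1), near the base point,
$$\varrho^{2+\delta}\le C\big(|\tilde x|^{2+\delta}+|t-\tau|^{1+\delta/4}\big). \tag{4.3}$$
For (i), take the function from Lemma 4.2(ii) and add $|t-\tau|^{1+\delta/8}$.

For (ii), let $(a,p,X)\in J^+\phi(\tau,\xi)$. Taking $t=\tau$ gives $p=D\phi$ and $X\ge D^2\phi$. Moving along the curve $\tilde x=0$ gives $a=\partial\phi$. The claim follows because $f$ is nondecreasing in $X$. ∎

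## 5. Second order equations

### 5.1 Doubling of variables

Define the doubled Hamiltonian
$$\hat g\big((x,y),(p,p')\big)=g(x,p)-g(y,-p').$$
Test functions for $\hat g$ will be called *doubled test functions*. The following result replaces the theorem on sums. We prove it by a blow-up under which the noise disappears.

**Proposition 5.1.** *Let $u$ be a subsolution, $v$ a supersolution and $\Phi$ a doubled test function. Suppose that $u(t,x)-v(t,y)-\Phi$ has a local maximum at $(\tau,\xi,\zeta)$, with $0<\tau<T$. Let $(a,(p,-q),\mathbf A)$ be the jet of $\Phi$ there. Then for every $\varepsilon>0$ there are symmetric matrices $X,Y$ such that*
$$\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le\mathbf A+\varepsilon I,\qquad a\le f(\xi,u(\tau,\xi),p,X)-f(\zeta,v(\tau,\zeta),q,Y).$$

*Proof.* For $r>0$ and any function $w$, define
$$\mathcal R_rw(t,x)=r^{-2}\big(w-w(\tau,\xi)-\Pi[p]\big)\big(\tau+r^2t,\ \xi+rx-g^k_p(\xi,p)B^k_{\tau,\tau+r^2t}\big).$$
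Put $U_r=\mathcal R_ru$. Define $W_r$ from $v$ in the same way, with $(\zeta,q)$ in place of $(\xi,p)$.

The polynomial $\Pi$ of $\hat g$ at $(p,-q)$ is $\Pi[p](t,x)-\Pi[q](t,y)$, and its moving coordinates are $(\tilde x,\tilde y)$. Thus (4.1) and (4.3) give, locally uniformly as $r\to0$,
$$U_r(t,x)-W_r(t,y)\le\Psi(t,x,y)+o(1),\qquad \Psi=at+\tfrac12\langle\mathbf A(x,y),(x,y)\rangle. \tag{5.1}$$

*Step 1: separate bounds.* Let $K=|\mathbf A|+4$. Take test functions $\phi$ and $\psi$ with jets $(0,p,KI)$ at $(\tau,\xi)$ and $(0,q,-KI)$ at $(\tau,\zeta)$. Normalize them to agree with $u$ and $v$ at these points. Locally,
$$(u-\phi)(t,x)+(\psi-v)(t,y)\le C|t-\tau|-|\tilde x|^2-|\tilde y|^2. \tag{5.2}$$

Fix a small $\rho>0$. For large $C_1$, the subsolution inequality prevents $u-\phi-C_1(t-\tau)$ from having a local maximum near $(\tau,\xi)$. This remains true after subtracting a smooth increasing function of time. Hence this function obeys the maximum principle on cylinders.

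By (5.2) at $t=\tau$, $y=\zeta$, and by semicontinuity, the function is at most $-\rho^2/2$ when $|x-\xi|=\rho$ and $t$ is close to $\tau$. Therefore
$$m_1(t)=\max_{|x-\xi|\le\rho}(u-\phi)(t,x)-C_1(t-\tau)$$
satisfies $m_1(t_2)\le\max\{m_1(t_1),-\rho^2/2\}$ for $t_1<t_2$ near $\tau$. Since $m_1(\tau)=0$, we have $m_1\ge0$ before $\tau$ and $m_1\le0$ after $\tau$.

The same holds for the function $m_2$ built from $\psi-v$. By (5.2), $m_1+m_2\le C|t-\tau|$. Consequently each of $m_1,m_2$ is at most $C|t-\tau|$. After rescaling,
$$U_r(t,x)\le C(|t|+|x|^2)+o(1),\qquad -W_r(t,y)\le C(|t|+|y|^2)+o(1). \tag{5.3}$$

*Step 2: the limiting equations.* Let $Q(x)=e\cdot x+\frac12\langle Xx,x\rangle$. Take $\phi_r$ from Lemma 4.2(ii), with jet $(0,p+re,X)$ at $(\tau,\xi)$. On rescaled compact sets, (2.1) gives
$$\Pi[p+re]-\Pi[p]=re\cdot\tilde x+O(r^{1+4\kappa}),$$
and changing $p$ to $p+re$ moves $\tilde x$ by $O(r^{1+2\kappa})$. Hence $Q_r=\mathcal R_r\phi_r\to Q$ locally uniformly.

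Suppose that $U_r-Q_r-\vartheta(t)$, with $\vartheta$ smooth, has a local maximum at a point $(t_r,x_r)$ of a fixed compact set. Equicontinuity of the jets yields
$$\vartheta'(t_r)\le f(\xi,u_r,p,X)+o(1). \tag{5.4}$$
Here $u_r$ is the value of $u$ at the corresponding point, and the error does not depend on $\vartheta$. The numbers $u_r$ are bounded. They tend to $u(\tau,\xi)$ if $U_r(t_r,x_r)$ stays bounded.

By compactness of $\Gamma$-convergence [10, Theorem 8.5], we may choose a sequence $r\to0$ along which $-U_r$ and $W_r$ $\Gamma$-converge, to $-U$ and $W$. For $U$, this means that $\limsup U_r(z_r)\le U(z)$ whenever $z_r\to z$, and that $U_r(z_r)\to U(z)$ for some such sequence.

By (5.3), $U(0,0)=W(0,0)=0$. By (5.4), $U$ is an ordinary viscosity subsolution of
$$U_t=f(\xi,u(\tau,\xi),p,D^2U),$$
since tests of the form $\vartheta(t)+Q(x)$ suffice. Likewise $W$ is a supersolution of $W_t=f(\zeta,v(\tau,\zeta),q,D^2W)$.

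*Step 3: passage to the limit in (5.1).* The sequences attaining $U(t,x)$ and $W(t,y)$ may use different times, so we first move both to a common earlier time.

Assume that both values are finite, and fix $\rho>0$. By (5.3), we can choose $Q=K'|\cdot-x|^2$ so that, for small $r$,
$$U_r-Q_r<U(t,x)-1\quad\text{on }[t-1,t+1]\times\{|\cdot-x|=\rho\}.$$
Here $Q_r\to Q$ comes from Step 2, with a constant added. By (5.4), for some $C'>0$ and every $t'\in(t-1,t)$, the function $U_r-Q_r-C'(\cdot-t')$ obeys the maximum principle on $[t',t+1)\times\{|\cdot-x|\le\rho\}$. If $C'(t-t')<1$, it follows that
$$\liminf_r\max_{|x'-x|\le\rho}U_r(t',x')\ge U(t,x)-C'(t-t').$$
The same argument applies to $-W_r$. Use (5.1) at time $t'$, and then let $t'\uparrow t$ and $\rho\downarrow0$. This proves $U(t,x)-W(t,y)\le\Psi(t,x,y)$, with equality at the origin.

*Step 4: conclusion.* Replace $U$ by its maximum with the spatially constant solution equal to $-1$ at $t=0$, and modify $W$ symmetrically. The functions are now finite, and $U-W-\Psi$ still has a local maximum at the origin.

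The parabolic theorem on sums [9, Theorem 8.3] applies; its bound on time derivatives follows from the two equations. It gives limiting jets $(a_1,0,X)$ of $U$ and $(a_2,0,Y)$ of $W$, with $a_1-a_2=a$ and with the stated matrix inequality. Subtracting the two viscosity inequalities completes the proof. ∎

### 5.2 The doubled test functions

Let $r$ range over negative integer powers of $2$, and put $z=(x-y)/r$. We use two kinds of profiles:

**(a)** $\psi(z)=|z|-r^{1/4}|z|^2$ on $\{\frac12<|z|<5\}$, with $M\in r\mathbb Z\cap[1,r^{-2}]$;

**(b)** $\psi(z)=K|z|^2$ on $\{|z|<2\}$, with $M=1$ and $K\in\mathbb N$ fixed.

The next proposition contains the main estimate. The exponent
$$\gamma=\tfrac12(1-1/\alpha)$$
is positive exactly because $\alpha>1$.

**Proposition 5.2.** *Almost surely, for all small $r$ and all admissible $M$, there is a doubled test function $\Phi$ on the indicated region, invariant under common integer translations of $x$ and $y$, such that*
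$$|\Phi-Mr\psi(z)|\le Mr^{3/2},\qquad|\partial\Phi|\le CMr^\gamma,$$
$$|D_x\Phi|\le CM,\qquad|D_x\Phi+D_y\Phi|\le Mr,$$
*and, for all $e,e'\in\mathbb R^d$,*
$$\langle D^2\Phi(e,e'),(e,e')\rangle\le\frac Mr\big\langle(D^2\psi(z)+r^{1/2}I)(e-e'),e-e'\big\rangle+CMr^\gamma|e'|^2.$$
*In case (b), the constants and the threshold for $r$ may depend on $K$.*

*Proof.* Put $N=\lceil r^{-1/\alpha}\rceil$. Then $N^{-1}\le r^{1/2}$ and $rN\le2r^{2\gamma}$. We look for $\Phi$ in the form
$$\Phi(t,x,y)=Mr\big[\psi(z)+N^{-1}V(t,\bar y,z)\big],\qquad \bar y=Ny,$$
where $V$ is $N$-periodic in all its space variables. With $S=D_{\bar y}V$ and $Q=D\psi+N^{-1}D_zV$,
$$D_x\Phi=MQ,\qquad -D_y\Phi=M(Q-rS).$$
Set $g_M(x,Q)=g(x,MQ)/M$. The diffusion coefficient of $\Phi$ equals $\hat g(\cdot,D\Phi)$ provided that the diffusion coefficient of $V$ equals $NG(\cdot,DV)$, where
$$G=\frac{g_M(y+rz,Q)-g_M(y,Q)}r+\int_0^1S\cdot D_pg_M(y,Q-srS)\,ds. \tag{5.5}$$
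We multiply $G$ by a fixed cutoff in $z$, equal to $1$ on the region, and periodize. In case (a) the cutoff vanishes near $z=0$.

We claim that $G$ satisfies (3.2) uniformly in $r$ and $M$. By (G), each $p$-derivative of $g_M$ is uniformly bounded in $C^\alpha$ at the relevant arguments. In case (a) this holds because $|Q|$ is close to $1$. The integral in (5.5) is therefore bounded as required.

For the first term it suffices to bound, for $h\in C^\alpha$, the $C^\alpha$ norm of
$$h_r(\bar y,z)=r^{-1}\big[h(\bar y/N+rz)-h(\bar y/N)\big].$$
The function $h_r$ is bounded, and $D_zh_r=Dh(\bar y/N+rz)$ is bounded in $C^{\alpha-1}$. Moreover
$$D_{\bar y}h_r=(rN)^{-1}\big[Dh(\bar y/N+rz)-Dh(\bar y/N)\big].$$
Since $r\le1/N$ for small $r$,
$$\|D_{\bar y}h_r\|_{\alpha-1}\le C\,\frac{r^{\alpha-1}+N^{1-\alpha}}{rN}\|h\|_\alpha\le\frac{C}{rN^\alpha}\|h\|_\alpha\le C\|h\|_\alpha.$$
This proves the claim.

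Let $V$ be the corrector of $NG$ with $\Lambda=N^2r^{-\gamma}$. By (3.1),
$$\mathbb P(E^c)\le C_qN^{2d+2}r^{-\gamma+\gamma q/2}.$$
There are at most $r^{-3}$ values of $M$. Taking $q$ large and using Borel–Cantelli, we get $\sup_t\|V_t\|_{1+\alpha}<1$ for all small $r$ and all $M$. Proposition 4.1 shows that $\Phi$ is a doubled test function.

A displacement $(e,e')$ of $(x,y)$ moves $(\bar y,z)$ by $(Ne',(e-e')/r)$. The bounds on $\Phi$, $D\Phi$ and $D^2\Phi$ follow by differentiation.

It remains to estimate $\partial\Phi$ by (4.2). The Itô drift is bounded by $CMrN^{-1}\Lambda\le CMr^\gamma$. The correction $c^{kk}$ is a sum of derivatives of $MrG^k(\cdot,DV)$ in the directions
$$(e,e')=\big(D_pg^k_M(x,Q),\ D_pg^k_M(y,Q-rS)\big).$$
These satisfy $|e'|\le C$ and $|e-e'|\le Cr$. Hence $|c^{kk}|\le CMr(N+1)\le CMr^\gamma$. ∎

### 5.3 Proof of Theorem 2.2

We work on the event where (2.1), Lemma 4.2 and Proposition 5.2 hold, the last for all $K\in\mathbb N$.

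**(i) Comparison.** Suppose that $u\le v$ fails. For some $\eta>0$,
$$\mu=\max_{t,x}\Big\{u(t,x)-v(t,x)-\frac\eta{T-t}\Big\}>0.$$
Put
$$w(t,x,y)=u(t,x)-v(t,y)-\frac\eta{T-t}-\mu,\qquad m(r)=\max_{t,\ |x-y|\le r}w.$$
The function $m$ is nonnegative and nondecreasing, and $m(0+)=0$. Also $w(0,x,y)\le-\mu/2$ near the diagonal.

Let $\Phi$ be given by Proposition 5.2. Suppose that $w-\Phi$ has an interior local maximum at which $u(t,x)\ge v(t,y)$. By (F), the difference of the lower order terms there is at most $CM^2r$.

For each matrix field $\Sigma$ in (F), choose orthonormal bases $(e_i)$ and $(e_i')$, and set $h_i=\Sigma(x)e_i-\Sigma(y)e_i'$. Apply Proposition 5.1 to $\Phi+\eta/(T-t)$. Evaluate its matrix inequality on the vectors $(\Sigma(x)e_i,\Sigma(y)e_i')$, sum over $i$, and let $\varepsilon\to0$. This gives
$$\frac\eta{T^2}\le\frac Mr\sup_\Sigma\sum_i\big\langle(D^2\psi(z)+r^{1/2}I)h_i,h_i\big\rangle+CMr^\gamma+CM^2r. \tag{5.6}$$

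*Step 1: $m(r)\le Cr$.* Put
$$s_r=\max\Big\{1,\frac{m(2r)-m(r)}r\Big\}.$$
Use profile (a), with $M$ the smallest element of $r\mathbb Z$ such that $M\ge\frac13s_r+\frac23s_{2r}$. Then $Mr\le C$ and $m(4r)\le m(r)+3Mr$.

In (5.6), choose $e_1$ parallel to $\Sigma(y)^{-1}z$, and take $e_1'=-e_1$ and $e_i'=e_i$ for $i>1$. Then $h_i=O(r)$ for $i>1$. Up to an error $O(r)$, the vector $h_1$ is parallel to $z$ and has length at least $2\lambda$. Moreover
$$\langle D^2\psi\,h,h\rangle=|h^\perp|^2/|z|-2r^{1/4}|h|^2,$$
where $h^\perp$ is the component of $h$ orthogonal to $z$. The right side of (5.6) is therefore at most
$$M\big(-8\lambda^2r^{-3/4}+Cr^{-1/2}\big),$$
which is negative for small $r$. So no such interior maximum exists.

On the annulus $r\le|x-y|\le4r$ we have $\big|\Phi-M|x-y|\big|\le17Mr^{5/4}$. We claim that, on this annulus,
$$w\le m(r)+M(|x-y|-r)+34Mr^{5/4}. \tag{5.7}$$
Otherwise, at a maximum point of $w-\Phi$ over the annulus,
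$$w>m(r)+M(|x-y|-r)\ge0.$$
This excludes $t=0$ and both boundary spheres, and it implies $u(t,x)>v(t,y)$. We have just ruled out such a point, so (5.7) holds.

Taking $|x-y|\le2r$ in (5.7), we obtain
$$s_r\le(1+Cr^{1/4})\big(\tfrac13s_r+\tfrac23s_{2r}\big),\qquad\text{hence}\qquad s_r\le(1+C'r^{1/4})s_{2r}.$$
The product of these factors over dyadic $r$ converges, so $s_r$ is bounded. Since $m(0+)=0$, summation gives $m(r)\le(K-1)r$ for some integer $K$ and all small dyadic $r$.

*Step 2: the contradiction.* Use profile (b) with this $K$. On $|x-y|=r$ we have $w-\Phi\le-r+r^{3/2}$. On the diagonal, the maximum of $w-\Phi$ is at least $-r^{3/2}$.

For small $r$, the maximum over $|x-y|\le r$ is thus attained at a point with $|x-y|<r$ and $w\ge-2r^{3/2}$. At this point $t>0$ and $u(t,x)>v(t,y)$. Taking $e_i'=e_i$ in (5.6) gives $\eta/T^2\le Cr^\gamma$, which is false for small $r$. This proves (i).

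**(ii) Existence.** By Lemmas 4.2(i) and 4.3(ii), the functions $\phi-Ct$ and $\phi+Ct$, with $C$ large, are sub- and supersolutions. Their initial values can approximate $u_0$ uniformly from below and from above.

Let $u$ be the supremum of all subsolutions whose initial value is at most $u_0$. By comparison with these barriers, $u$ is bounded, and its semicontinuous envelopes satisfy $u^*(0,\cdot)=u_*(0,\cdot)=u_0$.

By Lemma 4.3(i), it suffices to test at strict local maxima. A strict local maximum of $u^*-\phi$ is a limit of local maxima of $w-\phi$, with $w$ in the family and with convergence of the values. Hence $u^*$ is a subsolution, and $u=u^*$.

Suppose that $u_*$ is not a supersolution. Then some test function $\phi$ touches $u_*$ strictly from below and satisfies $\partial\phi<f(x,\phi,D\phi,D^2\phi)$ nearby. For small $\varepsilon>0$, replace $u$ locally by $\max(u,\phi+\varepsilon)$. By Lemma 4.3(ii), this gives a member of the family that exceeds $u$ somewhere, a contradiction. Comparison now yields $u^*\le u_*$, so $u$ is the unique solution.

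**(iii) Adaptedness and consistency.** Fix $t<T$. Consider the set of continuous triples $(B,\mathbb B,u)$ on $[0,t]$ for which $u$ violates Definition 2.1. This set is a countable union of closed sets. Indeed, one may restrict the base point and jet to compact sets, and take $C$, $\delta$, the size of the neighborhood and the amount of the violation from a countable list.

The solution relation therefore has a Borel graph. Comparison also holds with $T$ replaced by $t$, so the relation is almost surely single valued. By the Lusin–Souslin theorem, $u|_{[0,t]}$ is a measurable function of the noise up to time $t$.

To an Itô solution with continuous paths in $C^{2+\varepsilon}$, apply Proposition 4.1 after stopping. Its drift $f+\frac12c^{kk}$ is jointly Hölder continuous by the first part of that proof. It is thus a test function with $\partial u=f$, and hence a solution by Lemma 4.3(ii).

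**(iv) Stability.** Decrease $\alpha$ slightly, so that $g_n\to g$ in the norms (3.2). Lemma 4.2 uses only countably many correctors. By Proposition 3.2, every subsequence has a further subsequence along which all of them converge almost surely. By (4.2), each test function of Lemma 4.2 is then a uniform limit, together with its jet, of test functions for $g_n$.

The barriers bound $u_n$ and control its initial values. By Lemma 4.3(i), the upper and lower half-relaxed limits of $u_n$ are a subsolution and a supersolution. Both equal $u_0$ at time $0$, so comparison shows that both equal $u$. This proves convergence in probability. ∎

## 6. First order equations

### 6.1 Construction of an approximate flow

We prove Theorem 2.4(i). Let $\Gamma^{n,i}$ denote the Picard iterates for $\sigma_n$. Induction and BDG give
$$\|\Gamma^i_{st}(x)-\Gamma^i_{s't'}(x')\|_{L^q}\le C_q\big(|s-s'|^{1/2}+|t-t'|^{1/2}+|x-x'|\big)^{\alpha^i}$$
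on bounded sets, with the same bound for $\Gamma^{n,i}$. They also give
$$\|\Gamma^{n,i}_{st}(x)-\Gamma^i_{st}(x)\|_{L^q}\le C_q\|\sigma_n-\sigma\|_\infty^{\alpha^i}.$$
By Kolmogorov's criterion, these fields have Hölder continuous versions whose norms are bounded in probability. Moreover $\Gamma^{n,m}\to\Gamma$ uniformly, in probability. Passing to a subsequence, we assume that this convergence is almost sure.

Apply Proposition 3.2 with
$$\theta=1,\qquad 1<\beta<\alpha+\tfrac12,\qquad \mathcal G(V)=2\sigma_n(\mathrm{id}+V/2).$$
Each map $\mathcal G$ is Lipschitz, and its bound $K\le C\|\sigma\|_\alpha$ is independent of $n$. Put $\Phi^n=\mathrm{id}+V^n/2$ and $b^n=-\Lambda AV^n/2$. Until the time $\varsigma_n$ at which $\|V^n\|_\beta$ reaches $1$,
$$d\Phi^n=b^n\,dt+\sigma_n(\Phi^n)\,dB,\qquad|D\Phi^n-I|\le\tfrac12,\qquad|b^n|\le C\Lambda.$$

Fix $s$ and $y$, and set
$$Z^i_t=\Phi^n_t(y)-\Gamma^{n,i}_{st}(\Phi^n_s(y))-\int_s^tb^n_r(y)\,dr.$$
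For $t\le\varsigma_n$ we have $Z^0_t=\int_s^t\sigma_n(\Phi^n_r(y))\,dB_r$ and
$$Z^{i+1}_t=\int_s^t\Big[\sigma_n(\Phi^n_r(y))-\sigma_n\big(\Gamma^{n,i}_{sr}(\Phi^n_s(y))\big)\Big]dB_r.$$
The last integrand is bounded by $C(|Z^i_r|+r-s)^\alpha$. By BDG and induction,
$$\|1_{\{t\le\varsigma_n\}}Z^i_t\|_{L^q}\le C_q(t-s)^{\mu_i}. \tag{6.1}$$
The constants depend on $\Lambda$ but not on $n$. Recall that $\mu_m=\frac12+\alpha>1$.

Given $\varepsilon>0$, choose $\Lambda$ large by (3.1), and apply Lemma 3.3 to $1_EZ^m$. We obtain events $E_n$ with $\mathbb P(E_n)\ge1-\varepsilon$ on which the following hold, with deterministic constants independent of $n$:

* $\sup_t\|V^n_t\|_\beta\le1$;
* the joint Hölder norm of $V^n$ is bounded;
* $(\Phi^n,b^n)$ satisfies (2.3) for $\sigma_n$.

Fix a sample point belonging to infinitely many $E_n$. By Arzelà–Ascoli and interpolation, any sequence of these indices has a subsequence along which $V^n$ converges in $C([0,T];C^{\beta'})$, where $1<\beta'<\beta$. Then $\Phi^n$, $D\Phi^n$ and $b^n$ converge uniformly.

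The limit satisfies (2.3) and $|D\Phi-I|\le\frac12$, so it is an approximate flow for $\sigma$. Since $\mathbb P(\limsup E_n)\ge1-\varepsilon$ and $\varepsilon$ is arbitrary, (i) follows. ∎

### 6.2 Comparison, existence and stability

Let $(\Phi,b)$ be any approximate flow. Put $v(t,y)=u(t,\Phi_t(y))$ and $J=(D\Phi^*)^{-1}$. If $\xi=\Phi_\tau(y_0)$ and $x=\Phi_t(y)$, then (2.3) gives
$$x-\Gamma_{\tau t}(\xi)=D\Phi_\tau(y_0)(y-y_0)+b_\tau(y_0)(t-\tau)+o(t-\tau+|y-y_0|).$$
Thus $(a,p)$ is admissible in Definition 2.3 exactly when $(a+p\cdot b,\ D\Phi^*p)$ is a superdifferential of $v$ relative to $t\ge\tau$.

For continuous functions, these one-sided tests are equivalent to the usual ones, by the penalization $\varepsilon/(t-\tau)$. Hence $u$ is a subsolution or supersolution of (1.2) if and only if $v$ is one, in the ordinary viscosity sense, of
$$-v_t+\tilde H(t,y,Dv)=0,\qquad \tilde H(t,y,q)=H(\Phi_t(y),Jq)+b_t(y)\cdot Jq. \tag{6.2}$$
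By (H), with new constants and a new modulus,
$$q\cdot\tilde H_q-\tilde H\ge c|q|^\nu-C,\qquad|\tilde H(t,y,q)-\tilde H(s,y',q)|\le\varpi(|t-s|+|y-y'|)(1+|q|^\nu).$$

These bounds give comparison for bounded semicontinuous sub- and supersolutions of (6.2), by a classical scaling argument. For $0<\mu<1$, integration of the first bound yields
$$\mu\tilde H(t,y,q/\mu)\ge\tilde H(t,y,q)+(1-\mu)(c|q|^\nu-C).$$
If $v$ is a subsolution, then $v^\mu=\mu v-(1-\mu)(C+c)(T-t)$ therefore satisfies
$$-v^\mu_t+\tilde H(t,y,Dv^\mu)\le-(1-\mu)c\,(1+|Dv^\mu|^\nu).$$

Let $v'$ be a supersolution, and suppose that $v^\mu-v'$ exceeds its maximum at time $T$ somewhere in $(0,T)\times\mathbb T^d$. Subtract a small multiple of $1/t$, and double time and space with a quadratic penalty. At the maximum point,
$$(1-\mu)c(1+|q|^\nu)\le\varpi(|t-s|+|y-y'|)(1+|q|^\nu).$$
This is impossible once the penalty is large. Letting $\mu\uparrow1$ proves comparison on $(0,T]$, and for continuous functions it extends to $t=0$.

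Perron's method, with barriers $\psi(y)\pm C(T-t)$ for smooth $\psi$, gives existence. To include $t=0$, first extend $\tilde H$ constantly to negative times. The same barriers and half-relaxed limits show that the solution depends continuously on $\tilde H$, under locally uniform convergence, and on the terminal value. This proves Theorem 2.4(ii).

For $\sigma_n$, the true stochastic flow [15] satisfies (6.1) with $b=0$, so it is an approximate flow. The solution of Definition 2.3 is therefore the Doss–Sussmann solution $u_n$. On $E_n$, we may also compute $u_n$ from (6.2) using $(\Phi^n,b^n)$.

The compactness from Section 6.1, the stability of (6.2) and the uniqueness of $u$ now give
$$1_{E_n}\|u_n-u\|_\infty\to0\quad\text{almost surely}$$
along the subsequence chosen there. Since $\varepsilon$ is arbitrary, this subsequence is Cauchy in probability, with limit $u$. Every subsequence contains one of this kind. This proves (iii). ∎

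## 7. Sharpness of the exponents

### 7.1 Proof of Theorem 2.5(i)

Take
$$g(x)=\sum_{i\ge1}i\,2^{-i}\cos(2\pi2^ix),$$
which belongs to $C^\alpha$ for every $\alpha<1$. The function $v=u_n-g_nB$ solves
$$v_t=f(v_{xx}+g_n''B_t).$$
This is a uniformly parabolic Bellman equation with Hölder continuous data. By the Evans–Krylov theory [17, Chapter XIV], it has a classical solution with $v_t,v_{xx}$ Hölder continuous. By Theorem 2.2(iii), this classical solution does give $u_n$.

Put $I_n=\int_0^t\!\int|\partial_x^2u_n|\,dx\,ds$. Since $f(X)=2X+|X|$ and $g_n$ has mean zero, $\int u_n(t,x)\,dx=I_n$.

For the Fourier coefficient at frequency $k=2^i$, we have
$$\hat g_n(k)B_s=\hat u_n(s,k)-\int_0^s\varphi_r\,dr,\qquad\int_0^t|\hat u_n(s,k)|\,ds\le k^{-2}I_n,\qquad\int_0^t|\varphi_s|\,ds\le3I_n,$$
where $\varphi$ is the $k$th Fourier coefficient of $f(\partial_x^2u_n)$. Taking increments of length $h=k^{-2}$ gives
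$$|\hat g_n(k)|\int_0^{t-h}|B_{s,s+h}|\,ds\le5k^{-2}I_n.$$
Since $k\hat g_n(k)\to i/2$, it follows that
$$\liminf_nI_n\ge\frac i{10}\,h^{-1/2}\int_0^{t-h}|B_{s,s+h}|\,ds.$$
As $i\to\infty$, the quantity $h^{-1/2}\int_0^{t-h}|B_{s,s+h}|\,ds$ tends to $t\sqrt{2/\pi}$ in $L^2$, and hence almost surely along a subsequence. Therefore $I_n\to\infty$ almost surely. ∎

### 7.2 Proof of Theorem 2.5(ii)

Assouad's theorem [1] states that a doubling metric space, with its metric raised to a power in $(0,1)$, embeds bi-Lipschitz into a Euclidean space. Hence there is $S:\mathbb T\to\mathbb R^\ell$ with
$$c\operatorname{dist}(a,b)\le|S(a)-S(b)|^2\le C\operatorname{dist}(a,b).$$
Set $\sigma_k(x)=(0,S_k(x_1))$, and fix $(t,x)$ with $t<T$. For a deterministic Lipschitz path $z$ on $[t,T]$ with $z_t=x_1$, put
$$I(z)=\int_t^TS(z_s)\cdot dB_s.$$
Define $I_n$ in the same way from the mollification $S_n$. Integration by parts defines $I_n(z)$ for all such paths simultaneously.

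The flow of $\sigma_n$ is $\Phi_s(y)=(y_1,y_2+S_n(y_1)\cdot B_s)$. Equation (6.2) is then the Bellman equation with Lagrangian $\frac12|D\Phi_s(Y)\dot Y|^2$. Choosing a trajectory with $D\Phi_s(Y)\dot Y=(\dot z,0)$ gives
$$-1\le u_n(t,x)\le\cos2\pi\big(x_2+I_n(z)\big)+\tfrac12\int_t^T|\dot z_s|^2ds. \tag{7.1}$$

Let $\mathcal D$ be the countable set of piecewise linear paths from $x_1$ with rational slopes and with breakpoints at rational fractions of $[t,T]$. For rational $\varepsilon\ge0$, put
$$\mathcal M(\varepsilon)=\sup\{I(z):z\in\mathcal D,\ |\dot z|\le\varepsilon\}.$$
We claim that $\mathcal M(\varepsilon)=\infty$ almost surely when $\varepsilon>0$.

Fix $z\in\mathcal D$ and a rational $\varepsilon'>0$. Divide $[t,T]$ into equal intervals of length $h$. Let $\chi_i$ be the tent function on the $i$th interval, with slopes $\pm\varepsilon'$. The variables $\zeta_i=I(z+\chi_i)-I(z)$ are independent centered Gaussians, with variances comparable to $\varepsilon'h^2$.

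Adding to $z$ the tents for which $\zeta_i>0$ increases $I$ by $\sum_i\zeta_i^+$. This sum has variance $O(h)$ and mean at least $c_0\sqrt{\varepsilon'}$, where $c_0>0$ does not depend on $z$ or $\varepsilon'$. Letting $h\to0$ and using the countability of $\mathcal D$, we get almost surely
$$\mathcal M(\varepsilon+\varepsilon')\ge\mathcal M(\varepsilon)+c_0\sqrt{\varepsilon'}.$$
Iterating $N$ times gives $\mathcal M(\varepsilon)\ge\mathcal M(0)+c_0\sqrt{N\varepsilon}$. Since $N$ is arbitrary, the claim follows.

For each $z\in\mathcal D$, $I_n(z)\to I(z)$ in probability. So, with probability tending to one, the oscillation of $I_n$ over the $\varepsilon$-Lipschitz paths from $x_1$ exceeds $1$. This set of paths is convex, and $I_n$ is continuous along segments. Its range therefore contains an interval of length $1$.

By (7.1), with probability tending to one,
$$u_n(t,x)\le-1+\varepsilon^2T/2.$$
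Since $\varepsilon$ is arbitrary, $u_n(t,x)\to-1$ in probability. ∎

## References

[1] P. Assouad, Plongements lipschitziens dans $\mathbb R^n$, *Bull. Soc. Math. France* 111 (1983).

[2] H. Bahouri, J.-Y. Chemin and R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[3] D. Becherer, N. Perkowski, Y. Sun and C. Villanueva Mariz, Viscosity solutions for singular HJB equations: BSDE representations and stochastic control, arXiv:2609.13828.

[4] R. Buckdahn, I. Bulla and J. Ma, Pathwise Taylor expansions for Itô random fields, *Math. Control Relat. Fields* 1 (2011).

[5] R. Buckdahn, C. Keller, J. Ma and J. Zhang, Fully nonlinear stochastic and rough PDEs: classical and viscosity solutions, *Probab. Uncertain. Quant. Risk* 5 (2020); arXiv:1501.06978.

[6] R. Buckdahn and J. Ma, Stochastic viscosity solutions for nonlinear stochastic partial differential equations, Parts I and II, *Stochastic Process. Appl.* 93 (2001).

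[7] R. Buckdahn and J. Ma, Pathwise stochastic control problems and stochastic HJB equations, *SIAM J. Control Optim.* 45 (2007).

[8] M. Caruana, P. Friz and H. Oberhauser, A (rough) pathwise approach to a class of non-linear stochastic partial differential equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 28 (2011).

[9] M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).

[10] G. Dal Maso, *An Introduction to Γ-Convergence*, Birkhäuser, 1993.

[11] G. Da Prato, S. Kwapień and J. Zabczyk, Regularity of solutions of linear stochastic equations in Hilbert spaces, *Stochastics* 23 (1987).

[12] P. Friz, P. Gassiat, P.-L. Lions and P. E. Souganidis, Eikonal equations and pathwise solutions to fully non-linear SPDEs, *Stoch. Partial Differ. Equ. Anal. Comput.* 5 (2017).

[13] P. Imkeller and B. Schmalfuss, The conjugacy of stochastic and random differential equations and the existence of global attractors, *J. Dynam. Differential Equations* 13 (2001).

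[14] H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, *J. Differential Equations* 83 (1990).

[15] H. Kunita, *Stochastic Flows and Stochastic Differential Equations*, Cambridge University Press, 1990.

[16] Y. Le Jan and O. Raimond, Integration of Brownian vector fields, *Ann. Probab.* 30 (2002).

[17] G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[18] P.-L. Lions, B. Seeger and P. E. Souganidis, Interpolation results for pathwise Hamilton–Jacobi equations, arXiv:2007.02440.

[19] P.-L. Lions and P. E. Souganidis, Fully nonlinear stochastic partial differential equations, *C. R. Acad. Sci. Paris Sér. I* 326 (1998), and its sequels in volumes 327 (1998) and 331 (2000).

[20] A. Porretta and E. Priola, Global Lipschitz regularizing effects for linear and nonlinear parabolic equations, *J. Math. Pures Appl.* 100 (2013).

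[21] B. Seeger, Perron's method for pathwise viscosity solutions, *Comm. Partial Differential Equations* 43 (2018).

[22] P. E. Souganidis, Pathwise solutions for fully nonlinear first- and second-order partial differential equations with multiplicative rough time dependence, arXiv:1809.01748.

[23] S. Watanabe and T. Yamada, On the uniqueness of solutions of stochastic differential equations II, *J. Math. Kyoto Univ.* 11 (1971).

[24] A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, *Math. USSR Sb.* 22 (1974).
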